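\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}

\title{Flexibility of H\"older symplectic and contact homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $n\ge2$ there is an exponent $\alpha>1/2$ such that any compactly supported diffeomorphism of $\R^{2n}$ is a uniform limit of $\alpha$-H\"older homeomorphisms preserving the symplectic action of every closed Lipschitz curve. Such homeomorphisms violate the non-squeezing theorem even when they preserve volume. The contact version of the construction gives, for $n\ge2$, a locally $\alpha$-H\"older homeomorphism of $\R^{2n+1}$ onto the Heisenberg group $\mathbb H^n$ with $\alpha>1/2$, contrary to a conjecture of Gromov.
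\end{abstract}

\tableofcontents

\section{Introduction}

A mapping is of class $C^\alpha$ if it is locally $\alpha$-H\"older. When $\alpha>1/2$, a smooth 1-form can be integrated along any curve of class $C^\alpha$ (see Section~\ref{aux-section}). For a mapping $f$ of this class and smooth 1-forms $\theta,\beta$ we write $f^*\theta=\beta$ if
$$
\int_{f\circ c}\theta=\int_c\beta
$$
for every Lipschitz curve $c$. For closed 2-forms we write $f^*\omega=\sigma$ if this equality holds for local primitives of $\omega$ and $\sigma$ and all sufficiently small closed Lipschitz curves. For smooth $f$ these are the usual pullbacks.

Let $\omega_0$ be the standard symplectic form on $\R^{2n}=\C^n$, so that $\omega_0(p,ip)=|p|^2$, and let $\lambda=\frac12\omega_0(z,dz)$. A homeomorphism $f$ of $\R^{2n}$ of class $C^\alpha$, $\alpha>1/2$, is called \emph{symplectic} if $f^*\omega_0=\omega_0$. Equivalently, $f$ preserves the action $\int_c\lambda$ of every closed Lipschitz curve.

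\begin{theo}\label{main-theorem}
For every $n\ge2$ there exists $\alpha>1/2$ with the following property. For any compactly supported diffeomorphism $\varphi$ of $\R^{2n}$ and any $\varepsilon>0$ there is a compactly supported symplectic homeomorphism $f$ of class $C^\alpha$ such that $|f-\varphi|<\varepsilon$ everywhere. If $\varphi$ preserves volume, then $f$ can be chosen to preserve volume.
\end{theo}

Throughout the paper the exponent $\alpha>1/2$ depends only on the dimension. The value given by the proof is very close to $1/2$, and we have not tried to optimize it.

\begin{coro}\label{squeezing}
Let $n\ge2$ and $\varepsilon>0$. The unit ball of $\R^{2n}$ can be mapped
\begin{itemize}
\item into the ball of radius $\varepsilon$ by a symplectic homeomorphism of class $C^\alpha$;
\item into the cylinder $\{|z_1|<\varepsilon\}$ by a volume-preserving symplectic homeomorphism of class $C^\alpha$.
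\end{itemize}
\end{coro}

Thus Liouville's theorem, Gromov's non-squeezing theorem~\cite{Gro85} and the Eliashberg--Gromov $C^0$-rigidity theorem all fail in this class.

Our starting point is the work of M.\,Prasolov. He proved in~\cite{Pra25} that the enclosed area is the only obstruction to extending a biLipschitz mapping of the boundary of a square to an area-preserving biLipschitz homeomorphism of the plane. This result is a tool for contact topology in the Lipschitz category~\cite{Pra24}, where morphisms are defined by a weak pullback equation and not as limits of smooth morphisms (see~\cite{Jok} for the symplectic side). A basic question about such a definition is how much rigidity the equation alone enforces. In the H\"older scale the equation makes sense as soon as $\alpha>1/2$. In the plane it still forces $f$ to preserve area, by the degree formula of R.\,Z\"ust~\cite{Zus}. Theorem~\ref{main-theorem} shows that in higher dimensions it puts no restriction on the $C^0$-shape of $f$.

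We deduce Theorem~\ref{main-theorem} from a statement on manifolds. Let $(M,\omega)$ be a symplectic manifold. On a tubular neighborhood of the diagonal in $M\times M$ fix a primitive $\Theta$ of $\pr_2^*\omega-\pr_1^*\omega$ whose pullback to the diagonal is zero. Any two such primitives differ by an exact form. If $f$ is of class $C^\alpha$ and is close to the identity, and $c$ is a closed Lipschitz curve, we set
$$
\mathcal A_f(c)=\int_{(c,f\circ c)}\Theta .
$$
For smooth $f$ this is the symplectic area of a thin cylinder between $c$ and $f\circ c$.

\begin{theo}\label{symplectic-theorem}
Let $(M,\omega)$ be a symplectic manifold of dimension $2n\ge4$, let $\mu$ be any volume form on $M$, and let $\beta$ be a smooth 1-form with compact support. Then there is a $\mu$-preserving homeomorphism $f$ of class $C^\alpha$, with inverse of class $C^{1/3}$, such that
$$
\mathcal A_f(c)=\int_c\beta
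$$
for every closed Lipschitz curve $c$. In particular, $f^*\omega=\omega+d\beta$. The homeomorphism can be chosen arbitrarily $C^0$-close to the identity and equal to the identity outside a given neighborhood of $\supp\beta$.
\end{theo}

\begin{coro}\label{darboux}
Let $n\ge2$.
\begin{enumerate}[label=\arabic*)]
\item On a closed symplectic manifold $(M^{2n},\omega)$ every closed 2-form cohomologous to $\omega$ is the pullback of $\omega$ by a homeomorphism of class $C^\alpha$. Every closed 2-form on $\R^{2n}$, including zero, is locally the pullback of $\omega_0$ by such a homeomorphism.
\item The standard symplectic torus $\R^{2n}/\mathbb Z^{2n}$ has volume-preserving homeomorphisms $f$ of class $C^\alpha$, arbitrarily close to the identity, which satisfy $\mathcal A_f=0$ and have no fixed points.
\end{enumerate}
\end{coro}

Hamiltonian diffeomorphisms of the torus close to the identity satisfy $\mathcal A_f=0$, and they have at least $2n+1$ fixed points~\cite{CZ}. So the second statement is a failure of the Arnold conjecture.

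We also prove a contact version of Theorem~\ref{symplectic-theorem}.

\begin{theo}\label{contact-theorem}
Let $\theta$ be a contact form on a closed manifold $M$ of dimension $2n+1\ge5$, and let $\mu$ be any volume form on $M$. Let $\beta$ be either zero or a smooth 1-form homotopic to $\theta$ through nowhere vanishing 1-forms. Then there is a $\mu$-preserving homeomorphism $f$ of class $C^\alpha$, with inverse of class $C^{1/3}$ and arbitrarily $C^0$-close to the identity, such that $f^*\theta=\beta$.
\end{theo}

For example, by~\cite{BEM} one can take for $\beta$ an overtwisted contact form, whatever $\theta$ is. The case $\beta=0$ concerns the H\"older equivalence problem of M.\,Gromov~\cite{Gro96}. Let $\mathbb H^n$ be the Heisenberg group of dimension $2n+1$ with its Carnot--Carath\'eodory metric. The identity mapping $\R^{2n+1}\to\mathbb H^n$ is locally $\frac12$-H\"older. Gromov proved that no homeomorphism has exponent greater than $\frac{n+1}{n+2}$. The conjecture that $\frac12$ is the best exponent, even for embeddings of $\R^{n+1}$, also goes back to him (see~\cite{HMS}).

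\begin{coro}\label{heisenberg}
For every $n\ge2$ there is a locally $\alpha$-H\"older homeomorphism of the Euclidean space $\R^{2n+1}$ onto $\mathbb H^n$ with $\alpha>1/2$.
\end{coro}

The closest earlier results known to us give up either injectivity or the equation on a small set. Gromov's $h$-principle~\cite{Gro86} gives symplectic immersions of a large ball into a small one. A.\,Katok~\cite{Kat} showed that a symplectomorphism can move all but a small part of the volume of a ball into a thin cylinder (see~\cite{SSVZ} for quantitative results). S.\,Wenger and R.\,Young~\cite{WY} crossed the exponent $1/2$ for mappings into $\mathbb H^1$. They constructed proper $\alpha$-H\"older mappings $\R^3\to\mathbb H^1$ of degree one for all $\alpha<2/3$, but these mappings are not injective.

We use the iteration scheme of J.\,Nash~\cite{Nash}, with the quantitative bookkeeping of~\cite{CDS}. A fast motion along a small circle adds action in a prescribed direction. There is an obstacle: when the source and the target have the same dimension, adding such a motion to a mapping destroys injectivity. We therefore \emph{precompose} the mapping with a flow that is almost tangent to the level hyperplanes of the fast phase. The orbits are chosen so that their \emph{images} lie in complex directions tangent to the images of these hyperplanes. Then the size of the correction in the target does not depend on how degenerate the current mapping is, and this is what allows us to pass the exponent $1/2$. Oscillation transverse to the phase, with a small corrector making the field divergence free, is a standard device in convex integration for the Euler equations~\cite{DS}.

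The exponent in Theorem~\ref{main-theorem} cannot be close to $1$.

\begin{prop}\label{liouville}
A symplectic homeomorphism of $\R^{2n}$ of class $C^{\alpha}$ with $\alpha>\frac{2n}{2n+1}$ preserves volume.
\end{prop}

We do not determine the critical exponent. Our method does not apply to contact 3-manifolds, and it does not decide whether non-squeezing holds for all biLipschitz symplectic homeomorphisms.

\subsection{General plan of the proofs}

In Section~\ref{aux-section} we recall the Young integral and decompose 1-forms into a bounded number of primitive ones. Lemma~\ref{main-lemma} changes the pullback form by one primitive form, up to a small error and at a polynomial cost. It is the core of the paper, and we prove it in Section~\ref{lemma-section}. In Section~\ref{main-section} we apply it a bounded number of times to obtain one stage of the iteration (Lemma~\ref{stage}), and then prove Theorems~\ref{symplectic-theorem} and~\ref{contact-theorem} together. Theorem~\ref{main-theorem}, the corollaries and Proposition~\ref{liouville} are proved in Section~\ref{applications}.

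\section{Some auxiliary constructions}\label{aux-section}

Let $\alpha>1/2$, and let $u,v$ be $\alpha$-H\"older functions on $[a,b]$ with H\"older constants $[u]$ and $[v]$. By a theorem of L.\,C.\,Young~\cite{You} the Riemann--Stieltjes integral $\int u\,dv$ exists, and
\begin{equation}\label{young}
\left|\int_a^b\bigl(u-u(a)\bigr)\,dv\right|\le C_\alpha\,[u]\,[v]\,(b-a)^{2\alpha}.
\end{equation}
This defines the integral of a smooth 1-form along a curve of class $C^\alpha$, and shows that the integral is continuous under $C^\alpha$-convergence of curves. Every such curve is a $C^{\alpha'}$-limit of smooth curves for $\frac12<\alpha'<\alpha$. Hence the integral does not depend on coordinates, and exact forms have zero integral along closed curves.

We treat two cases at once. In the \emph{symplectic case} $d=\dim M=2n$, and the model is $\C^n$ with the form $\theta_0=\lambda$. In the \emph{contact case} $d=2n+1$, and the model is $\C^n\times\R$ with the form $\theta_0=dt+\lambda$. We always assume that $n\ge2$. Darboux coordinates on $M$ are those in which $\omega=d\theta_0$, respectively $\theta=\theta_0$.

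We fix an embedding of $M$ in a Euclidean space and use the induced metric. Differences of mappings into $M$ are taken in this Euclidean space. By $\|\cdot\|_k$ we denote the $C^k$-norm of a form. For a smooth function $h$ supported in a fixed compact set and $0<\alpha<1$ we have
\begin{equation}\label{interpolation}
|h|\le a,\quad |Dh|\le a',\quad a\le a'\qquad\Longrightarrow\qquad \|h\|_{C^\alpha}\le C\,a^{1-\alpha}(a')^{\alpha}.
\end{equation}
The \emph{size} of a diffeomorphism $f$ is the least number which bounds its derivatives of orders $1,2,3$ and the norm of $(Df)^{-1}$.

\begin{lemm}\label{atlas}
Let $K\subset M$ be compact. There is a finite cover of $K$ by relatively compact open sets $U_a$, colored in $d+1$ colors, such that sets of the same color are disjoint and each $\overline{U_a}$ lies in an open set $U_a'$ with two coordinate systems:
\begin{itemize}
\item source coordinates $x_1,\dots,x_d$, in which $\mu=\pm dx_1\wedge\dots\wedge dx_d$;
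\item Darboux coordinates, taking values in the unit ball.
\end{itemize}
Given a nowhere vanishing 1-form $\zeta$, we can also require that all coefficients of $\zeta$ in the source coordinates are positive on $\overline{U_a}$.
\end{lemm}

\begin{proof}
Both coordinate systems exist near every point. A linear change of determinant one makes all coefficients of $\zeta$ positive at this point, and hence near it. Take a triangulation fine enough for these neighborhoods. The open stars of the vertices of its barycentric subdivision form the required cover. The star of the barycenter of a $k$-simplex gets the color $k$.
\end{proof}

In the last situation we say that the atlas is \emph{adapted} to $\zeta$. We shrink the sets $U_a'$ so that both coordinate systems extend to neighborhoods of their compact closures. Fix functions $\pi_a\ge0$ with compact supports in $U_a$ such that $\sum\pi_a\le1$, with equality on $K$.

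A 1-form is called \emph{primitive} if for one color and one index $j$ it equals $b_a\,dx_j$ in each set $U_a$ of this color, with $\supp b_a\subset\supp\pi_a$, and vanishes elsewhere. Expanding the forms $\pi_a\eta$ in the source coordinates, we write any form $\eta$ supported in $K$ as a sum of $d(d+1)$ primitive forms. We call them the \emph{primitive parts} of $\eta$ and list them color by color. They are supported in $\supp\eta$. Their $C^0$- and $C^2$-norms exceed those of $\eta$ at most by a factor $C_0\ge1$ depending on the atlas.

\section{Proof of the main theorems}\label{main-section}

To a diffeomorphism $f$ close to the identity we assign the 1-form
$$
\gamma_f=(\id,f)^*\Theta\quad\text{in the symplectic case},\qquad \gamma_f=f^*\theta\quad\text{in the contact case}.
$$
The sign $\equiv$ will denote equality up to an exact form in the symplectic case, and equality in the contact case. In the contact case we always take $K=M$.

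\subsection{One stage of the iteration}

\begin{lemm}\label{stage}
There is an integer $B\ge2$, depending only on $d$, with the following property. For given $M$, $K$ and an atlas as above there exist $\varepsilon_0>0$ and $C$ such that the following holds for all sufficiently large $\Lambda$ and all $\delta\in[1/\Lambda,\Lambda]$.

Let $f$ be a $\mu$-preserving diffeomorphism of size at most $\Lambda$, equal to the identity outside $K$, with $\dist(f,\id)\le\varepsilon_0$. Let $\rho_1,\dots,\rho_N$, where $N\le2d(d+1)$, be primitive forms with $\|\rho_k\|_0\le\delta$ and $\|\rho_k\|_2\le\Lambda$. Suppose that the $1/\Lambda$-neighborhood $O$ of the union of their supports lies in $K$. In the contact case suppose also that for each $k$
\begin{equation}\label{positivity}
\text{all coefficients of }\ \gamma_f+\rho_1+\dots+\rho_{k-1}\ \text{ are at least }\Lambda^{-2}
\end{equation}
in the sets $U_a$ of the color of $\rho_k$.

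Then there are a $\mu$-preserving diffeomorphism $f'$ and a smooth 1-form $r$ such that
\begin{enumerate}[label=\arabic*)]
\item $\gamma_{f'}\equiv\gamma_f+\rho_1+\dots+\rho_N+r$ and $\|r\|_0\le\Lambda^{-3}$;
\item the size of $f'$ and the norm $\|r\|_2$ are at most $\Lambda^{B-1}$;
\item $\dist(f',f)\le1/\Lambda$ and $\|f'^{-1}-f^{-1}\|_{C^{1/3}}\le1/\Lambda$;
\item $\|f'-f\|_{C^\alpha}\le C\sqrt\delta\,\Lambda^{B(\alpha-1/2)}$ for $\frac12\le\alpha<1$;
\item $f'=f$ and $r=0$ outside $O$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $\varepsilon_0$ so that any mapping $2\varepsilon_0$-close to the identity, and equal to it outside $K$, sends $\overline{U_a}$ into $U_a'$. In the symplectic case we also require that its graph lies in the domain of $\Theta$. By the chain rule, if $L$ is large and the size of such a mapping is at most $L$, then its size in the coordinates is at most $L^4$, and conversely.

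Let $m\ge16$ and $C_1\ge1$ be the constants of Lemma~\ref{main-lemma}. Put
$$
L_1=\Lambda^4,\qquad \nu_k=L_k^m,\qquad L_{k+1}=\nu_k^{16C_1}.
$$
We add the forms $\rho_k$ one by one. At the $k$-th step we apply Lemma~\ref{main-lemma} in all the sets $U_a$ of the color of $\rho_k$ simultaneously, using the source coordinates (suitably permuted) in $U_a$ and the Darboux coordinates in $U_a'$. The parameters of that lemma are $L_k$ and a fixed multiple of $\delta$.

By conclusion 4) of Lemma~\ref{main-lemma} and the choice of $L_{k+1}$, the bounds on the size required at the next step are satisfied. By conclusion 2) the mappings stay within $1/\Lambda$ of $f$. The sum of the errors made so far is always at most $C\Lambda^{-8}\le\Lambda^{-3}$. Therefore in the contact case, by~\eqref{positivity}, all coefficients of the current form $\gamma$ are at least $1/L_k$. In particular $|\gamma\wedge dx_j|\ge1/L_k$, as the lemma requires.

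In the symplectic case the lemma describes the change of the pullback of $\lambda$, where $\lambda$ is written in the Darboux coordinates of $U_a'$. Near the diagonal of $U_a'$ the form $\Theta-\pr_2^*\lambda+\pr_1^*\lambda$ is closed. The old and the new graphs are connected by a homotopy with compact support in $U_a$. Hence $\gamma_f$ changes by the same form, up to the differential of a function with compact support in $U_a$.

This proves 1) and 5). Statement 2) holds if $B$ is so large that $L_{N+1}\le\Lambda^{B-1}$ for $N=2d(d+1)$. Such a $B$ depends only on $d$.

At the $k$-th step the mapping changes by at most $C\sqrt{\delta/\nu_k}$, and its derivative by at most $C\sqrt{\delta\nu_k}$. By~\eqref{interpolation} the $C^\alpha$-norm of the change is at most $C\sqrt\delta\,\nu_k^{\alpha-1/2}$. Since $\nu_k\le\Lambda^B$, this gives 4). The inverse mapping changes by at most $C\nu_k^{-2/5}$, and its derivative by at most $C\nu_k^{3/5}$. So the $C^{1/3}$-norm of its change is at most $C\nu_k^{-1/15}\le C\Lambda^{-4}$. This completes the proof of 3).
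\end{proof}

\subsection{The initial mapping in the contact case}

\begin{lemm}\label{initial}
Let $\beta$ be homotopic to the contact form $\theta$ through nowhere vanishing forms. Then for any $\varepsilon>0$ there is a $\mu$-preserving diffeomorphism $f$ with $\dist(f,\id)<\varepsilon$ and $\|f^*\theta-\beta\|_0<\varepsilon$.
\end{lemm}

\begin{proof}
Consider the space of smooth nowhere vanishing 1-forms with the $C^0$-topology. Let $\mathcal S$ be the set of those forms for which the conclusion holds for every $\varepsilon$. It is closed and contains $\theta$. It remains to show that it is open.

Let $\zeta\in\mathcal S$, and take an atlas adapted to $\zeta$. There is $\kappa>0$ with the following property: if $f^*\theta$ and $\zeta'$ are both $\kappa$-close to $\zeta$, then the primitive parts of $\zeta'-f^*\theta$ satisfy~\eqref{positivity} for all large $\Lambda$. Since $\zeta\in\mathcal S$, such an $f$ exists arbitrarily close to the identity. Lemma~\ref{stage}, with $\Lambda$ large depending on $f$, gives $f'$ with $\dist(f',f)\le1/\Lambda$ and $\|f'^*\theta-\zeta'\|_0\le\Lambda^{-3}$. So $\zeta'\in\mathcal S$.
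\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorems~\ref{symplectic-theorem} and~\ref{contact-theorem}]
Let $B$ be given by Lemma~\ref{stage}. Put
$$
\alpha=\frac12+\frac1{4B^2},\qquad \Lambda_{q+1}=\Lambda_q^B,\qquad \delta_0=1,\qquad \delta_{q+1}=\frac1{\Lambda_q}.
$$
The number $\Lambda_0$ will be chosen large after all other data are fixed. We construct $\mu$-preserving diffeomorphisms $f_q$ and smooth forms $\eta_q$ such that
\begin{equation}\label{induction}
\gamma_{f_q}\equiv\beta_q-\eta_q .
\end{equation}
The forms $\beta_q$ and the initial data are chosen as follows.
\begin{enumerate}[label=(\alph*)]
\item In the symplectic case $\beta_q=\beta$, $f_0=\id$ and $\eta_0=\beta$. The set $K$ is a compact neighborhood of $\supp\beta$ inside the given neighborhood.
\item In the contact case with $\beta\ne0$ we take $\beta_q=\beta$ and an atlas adapted to $\beta$. By Lemma~\ref{initial} we choose $f_0$ as close to the identity as we need, with $\eta_0=\beta-f_0^*\theta$ as small in $C^0$ as we need.
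\item In the contact case with $\beta=0$ we take $\beta_q=\delta_q\theta$, an atlas adapted to $\theta$, $f_0=\id$ and $\eta_0=0$.
\end{enumerate}

Suppose that $f_q$ and $\eta_q$ are constructed. We apply Lemma~\ref{stage} with $\Lambda=\Lambda_q$ to $f_q$ and to the following list: the primitive parts of $\eta_q$, and then, in case (c), the primitive parts of $\beta_{q+1}-\beta_q$. We set $f_{q+1}=f'$ and $\eta_{q+1}=-r$. Then~\eqref{induction} holds for $q+1$, and
$$
\|\eta_{q+1}\|_0\le\delta_{q+1}^3,\qquad \|\eta_{q+1}\|_2\le\Lambda_{q+1}/\Lambda_q,\qquad \text{size of }f_{q+1}\le\Lambda_{q+1}.
$$

Let us check the assumptions of the lemma. The listed forms have $C^0$-norms at most $\delta=C'\delta_q$, where $C'\ge1$ does not depend on $q$ or $\Lambda_0$. If $\Lambda_0$ is large, their $C^2$-norms are at most $\Lambda_q$, and $1/\Lambda_q\le\delta\le\Lambda_q$. By 3) and 5), the distance from $f_q$ to $f_0$ and the total growth of the supports are at most $\sum_q1/\Lambda_q$, which is as small as we wish.

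It remains to check~\eqref{positivity}. In case (b) every partial sum differs from $\beta$ by at most $C\|\eta_q\|_0$, so its coefficients are bounded below by a positive constant. In case (c) let $\kappa>0$ be a lower bound for the coefficients $\theta_j$ of $\theta$. While the parts of $\eta_q$ are being added, the partial sums differ from $\delta_q\theta$ by at most $C\delta_q^3$, and by zero if $q=0$. So their coefficients are at least $\kappa\delta_q/2$. After that, a partial sum in a set $U_a$ of the current color has the form
$$
\delta_q\theta-(\delta_q-\delta_{q+1})\Bigl(\sum_{a'}\pi_{a'}\theta+\pi_a\sum_{j<j_0}\theta_j\,dx_j\Bigr),
$$
where $a'$ runs over the sets of the earlier colors. Its $j$-th coefficient is at least $\delta_{q+1}\theta_j\ge\kappa/\Lambda_q$. Hence~\eqref{positivity} holds, and the induction goes through.

For $q\ge1$ we have $\delta_q=\Lambda_q^{-1/B}$. By 4),
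$$
\|f_{q+1}-f_q\|_{C^\alpha}\le C\Lambda_q^{-\frac1{2B}+\frac1{4B}}=C\Lambda_q^{-\frac1{4B}} .
$$
So $f_q$ converges in $C^\alpha$ to a mapping $f$. By 3) the inverse mappings converge in $C^{1/3}$. Therefore $f$ is a homeomorphism whose inverse is of class $C^{1/3}$. It preserves $\mu$, being a uniform limit of $\mu$-preserving mappings. It is close to the identity and equals the identity outside $K$.

Finally, let $c$ be a Lipschitz curve, closed in the symplectic case. Then $f_q\circ c\to f\circ c$ in $C^\alpha$. Hence $\int_c\gamma_{f_q}$ converges to $\mathcal A_f(c)$ in the symplectic case, and to $\int_{f\circ c}\theta$ in the contact case. By~\eqref{induction} it also converges to $\int_c\beta$.
\end{proof}

\section{Main lemma}\label{lemma-section}

In this section $\R^d$ is one of the two models, with the form $\theta_0$, and $e_1,\dots,e_d$ is its standard basis.

\begin{lemm}\label{main-lemma}
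There exist $m\ge16$ and $C_1\ge1$, depending only on $d$, such that the following holds for all sufficiently large $\Lambda$. Let $\nu=\Lambda^m$ and $1/\Lambda\le\delta\le\Lambda$. Let $f$ be a smooth embedding of an open set $U\subset\R^d$ into the unit ball of $\R^d$, of size at most $\Lambda$, and let $\gamma=f^*\theta_0$. Let $b$ be a smooth function with $|b|\le\delta$ and $\|b\|_2\le\Lambda$, whose support is compact and lies in $U$ together with its $1/\Lambda$-neighborhood. In the contact case suppose that $|\gamma\wedge dx_1|\ge1/\Lambda$ on $U$.

Then there are a divergence-free vector field $X$, a 1-form $r$ and a function $g$, all smooth and supported in the $\Lambda^{-2}$-neighborhood of $\supp b$, such that the time-one map $\psi$ of $X$ and the mapping $f'=f\circ\psi$ satisfy
\begin{enumerate}[label=\arabic*)]
\item $f'^*\theta_0=\gamma+b\,dx_1+r+dg$, where $|r|\le\Lambda^{-2}$, and $g=0$ in the contact case;
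\item $|f'-f|\le C_1\sqrt{\delta/\nu}$ and $|Df'|\le C_1\sqrt{\delta\nu}$;
\item $|X|\le\nu^{-2/5}$ and $|(Df')^{-1}|\le\nu^{3/5}$;
\item the size of $f'$ and the norm $\|r\|_2$ are at most $\nu^{C_1}$.
\end{enumerate}
\end{lemm}

The important feature of 2) is that no power of $\Lambda$ appears in it.

\begin{proof}
By $A$ we denote various powers $\Lambda^k$, where $k$ depends only on $d$ and not on $m$. By $C$ we denote constants depending only on $d$. We take $m$ much larger than all the finitely many exponents $k$ that occur. The forms $\gamma$ and $d\gamma=f^*d\theta_0$ involve only $f$ and $Df$, so their $C^2$-norms are at most $A$.

\smallskip\noindent{\bf Step 1.} We construct a family of loops tangent to the hyperplanes $x_1=\mathrm{const}$.

Define a linear mapping $\sigma_x:\C^n\to\R^d$ as follows. In the symplectic case $\sigma_x=(Df(x))^{-1}$. In the contact case $\sigma_xv=(Df(x))^{-1}\widehat v$, where $\widehat v$ is the vector in $\ker\theta_0$ at the point $f(x)$ whose projection to $\C^n$ is $v$. In both cases
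\begin{equation}\label{sigma}
d\gamma(\sigma_xv,\sigma_xv')=\omega_0(v,v'),\qquad |Df(x)\,\sigma_xv|\le C|v| .
\end{equation}
In the contact case the image of $\sigma_x$ is $\ker\gamma$.

Let $N(x)\in\C^n$ be the vector such that $dx_1(\sigma_xv)$ is the real scalar product of $N(x)$ and $v$. We claim that $|N|\ge1/A$. In the symplectic case this is seen by taking $v=Df(x)e_1$. In the contact case $\ker\gamma$ contains a unit vector $\xi$ with $dx_1(\xi)=|\gamma\wedge dx_1|/|\gamma|\ge1/A$, and $\xi=\sigma_xv$ with $|v|\le\Lambda$.

Let $p_1(x),\dots,p_n(x)$ be the projections of the standard basis vectors of $\C^n$ to the Hermitian orthogonal complement of $N(x)$. The trace of this projection is $n-1$, so
$$
\sum_{j=1}^n|p_j|^2=n-1>0 .
$$
Both $\sigma_xp_j$ and $\sigma_x(ip_j)$ lie in $\ker dx_1$.

Take a smooth function $\chi$ with values in $[0,1]$ and $\|\chi\|_2\le A$, equal to $1$ on $\supp b$ and supported in the $\frac12\Lambda^{-2}$-neighborhood of $\supp b$. For $s\in\R/2\pi\mathbb Z$ put
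$$
v(x,s)=\sum_{j=1}^n\sqrt{\frac2{(n-1)j}}\left(\frac{b}{\sqrt\delta}\cos js+i\chi\sqrt\delta\,\sin js\right)p_j,\qquad u(x,s)=\sigma_xv(x,s).
$$
Then $dx_1(u)=0$, and by~\eqref{sigma}
\begin{equation}\label{amplitude}
|Df\cdot u|+|Df\cdot\partial_su|\le C\sqrt\delta .
\end{equation}
Products of different harmonics have zero mean in $s$. The $j$-th harmonic contributes $b\chi|p_j|^2/(n-1)$ to $\frac12\omega_0(v,\partial_sv)$. So the mean of this expression is $b$, and by~\eqref{sigma}
\begin{equation}\label{area}
\tfrac12\,d\gamma(u,\partial_su)=b+\partial_sG
\end{equation}
for a unique function $G(x,s)$ with zero mean in $s$.

In the symplectic case put $w=0$. In the contact case the restriction of $\gamma$ to $\ker dx_1$ has norm $|\gamma\wedge dx_1|\ge1/\Lambda$. Let $T(x)$ be the shortest vector with $dx_1(T)=0$ and $\gamma(T)=1$, and put $w=-GT$. Thus in the contact case
\begin{equation}\label{horizontal}
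\gamma(u)=0,\qquad\gamma(w)=-G .
\end{equation}
The functions $u,w,G$ are trigonometric polynomials in $s$ of degree at most $2n$ with zero mean. Their coefficients are supported in $\supp\chi$ and have $C^2$-norms at most $A$.

\smallskip\noindent{\bf Step 2.} We construct the vector field.

To avoid a loss of derivatives, we mollify $u,w,G$ in $x$ at the scale $1/\nu$ and denote the results by $\widetilde u,\widetilde w,\widetilde G$. Their coefficients differ from the original ones by at most $A/\nu$ in $C^1$, have $C^2$-norms at most $A$, and have $C^4$-norms at most $\nu^2A$. The vectors $\widetilde u$ and $\widetilde w$ still lie in $\ker dx_1$.

Let $Y(x,s)$ be the primitive in $s$, with zero mean, of $\nu^{-1/2}\widetilde u+\nu^{-1}\widetilde w$, and let $Z(x)=Y(x,\nu x_1)$. Put
$$
X=\nu^{-1}\bigl(\partial_1Z-(\mathrm{div}\,Z)\,e_1\bigr).
$$
This field is divergence free and has the required support. The first component of $Z$ is zero, so the fast variable is not differentiated in $\mathrm{div}\,Z$. Therefore
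\begin{equation}\label{field}
X(x)=\bigl(\nu^{-1/2}u+\nu^{-1}w+R\bigr)(x,\nu x_1),
\end{equation}
where $R(x,s)$ and its first derivatives in $x$ and $s$ are $O(\nu^{-3/2}A)$. Below, functions of $(x,s)$ are evaluated at $s=\nu x_1$.

\smallskip\noindent{\bf Step 3.} We estimate the flow $\psi_t$ of $X$ for $|t|\le1$.

Only $R$ contributes to the first component $X_1$. So by~\eqref{field}, for $j\ge2$,
$$
\begin{aligned}
X&=\nu^{-1/2}u+O(\nu^{-1}A),& \partial_1X&=\nu^{1/2}\partial_su+O(A),& \partial_jX&=O(\nu^{-1/2}A),\\
X_1&=O(\nu^{-3/2}A),& \partial_1X_1&=O(\nu^{-1/2}A),& \partial_jX_1&=O(\nu^{-3/2}A).
\end{aligned}
$$
Along a trajectory both $x$ and $s=\nu x_1$ change by $O(\nu^{-1/2}A)$. Hence
\begin{equation}\label{trajectory}
X(\psi_t(x))=\nu^{-1/2}u(x,s)+O(\nu^{-1}A),\qquad
(\partial_1X)(\psi_t(x))=\nu^{1/2}\partial_su(x,s)+O(A).
\end{equation}

Consider the norm $|\xi|_*=\nu|\xi_1|+|(\xi_2,\dots,\xi_d)|$. By the table above, the operator norm of $DX$ with respect to it is $O(\nu^{-1/2}A)$. By Gronwall's inequality the same is true for $D\psi_t-I$. In particular, in the Euclidean norm,
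\begin{equation}\label{slow}
D\psi_t\,e_j=e_j+O(\nu^{-1/2}A)\ \ (j\ge2),\qquad \psi_t^*dx_1=dx_1+O(\nu^{-1/2}A),\qquad |D\psi_t|\le\nu^{1/2}A .
\end{equation}
Next,
$$
D\psi_t\,e_1=e_1+\int_0^t(\partial_1X)\circ\psi_\tau\,d\tau+\int_0^t(DX\circ\psi_\tau)(D\psi_\tau-I)e_1\,d\tau .
$$
Since $|e_1|_*=\nu$, the last integral is $O(A)$. So by~\eqref{trajectory}
\begin{equation}\label{fast}
D\psi_t\,e_1=t\,\nu^{1/2}\partial_su+O(A).
\end{equation}

\smallskip\noindent{\bf Step 4.} We prove 1). By Cartan's formula
$$
f'^*\theta_0-\gamma=\Phi+dh,\qquad \Phi=\int_0^1\psi_t^*(\iota_Xd\gamma)\,dt,\qquad h=\int_0^1\gamma(X)\circ\psi_t\,dt .
$$
By~\eqref{trajectory} and~\eqref{slow}, $\Phi(e_j)=O(\nu^{-1/2}A)$ for $j\ge2$. By~\eqref{trajectory} and~\eqref{fast},
$$
\Phi(e_1)=\int_0^1t\,d\gamma(u,\partial_su)\,dt+O(\nu^{-1/2}A).
$$
Together with~\eqref{area} this gives
\begin{equation}\label{Phi}
\Phi=(b+\partial_sG)\,dx_1+O(\nu^{-1/2}A).
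\end{equation}

In the symplectic case put $g_0(x)=\nu^{-1}\widetilde G(x,\nu x_1)$, $g=h+g_0$ and $r=\Phi-b\,dx_1-dg_0$. Since $dg_0=\partial_sG\,dx_1+O(\nu^{-1}A)$, we get $r=O(\nu^{-1/2}A)$.

In the contact case put $r=\Phi+dh-b\,dx_1$. By~\eqref{field} and~\eqref{horizontal}, $\gamma(X)=-\nu^{-1}G+\gamma(R)$. Hence
$$
d\bigl(\gamma(X)\bigr)=\bigl(-\partial_sG+O(\nu^{-1/2}A)\bigr)dx_1+O(\nu^{-1}A).
$$
We pull this form back by $\psi_t$, using~\eqref{slow} and the fact that $\partial_sG$ changes by $O(\nu^{-1/2}A)$ along a trajectory. We obtain $dh=-\partial_sG\,dx_1+O(\nu^{-1/2}A)$. By~\eqref{Phi}, again $r=O(\nu^{-1/2}A)$.

In both cases $|r|\le\Lambda^{-2}$ for large $m$, and $r$ and $g$ have the required supports.

\smallskip\noindent{\bf Step 5.} We prove the remaining estimates. By~\eqref{trajectory}, \eqref{slow} and~\eqref{fast},
$$
f'-f=\nu^{-1/2}Df\cdot u+O(\nu^{-1}A),\qquad Df'=\nu^{1/2}(Df\cdot\partial_su)\otimes dx_1+O(A).
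$$
Since $\delta\ge1/\Lambda$, the remainders are smaller than $\sqrt{\delta/\nu}$ and $\sqrt{\delta\nu}$ for large $m$. So 2) follows from~\eqref{amplitude}. We have $|X|\le\nu^{-1/2}A$, and $|(Df')^{-1}|\le\nu^{1/2}A$ by~\eqref{slow} with $t=-1$. This gives 3).

The derivatives of $X$ and $g_0$ of order at most three are bounded by $\nu^C$. The second and the third derivatives of $\psi_t$ satisfy linear differential equations with the matrix $DX$, whose right-hand sides are polynomial in the lower derivatives of $\psi_t$ and in the derivatives of $X$. The matrix $DX$ has norm at most $1$ with respect to $|\cdot|_*$, and this norm differs from the Euclidean one by a factor at most $2\nu$. So the derivatives of $\psi_t$ of order at most three are bounded by $\nu^C$. The same then holds for $f'=f\circ\psi$.

Finally, $r=\Phi-b\,dx_1-dg_0$ in the symplectic case and $r=\psi^*\gamma-\gamma-b\,dx_1$ in the contact case. Two derivatives of these expressions involve only two derivatives of $\gamma$, $d\gamma$, $b$ and $X$, and three derivatives of $\psi_t$ and $g_0$. This proves 4).
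\end{proof}

\section{Squeezing, fixed points and the Heisenberg groups}\label{applications}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
Apply Theorem~\ref{symplectic-theorem} to $\R^{2n}$ with the forms $\omega=\varphi^*\omega_0$, $\mu=\omega_0^n$ and $\beta=\lambda-\varphi^*\lambda$. Here we can take $\Theta=\pr_2^*\varphi^*\lambda-\pr_1^*\varphi^*\lambda$. We obtain a compactly supported volume-preserving homeomorphism $h$ of class $C^\alpha$, as close to the identity as we wish, such that for every closed Lipschitz curve $c$
$$
\int_{\varphi\circ h\circ c}\lambda=\int_{h\circ c}\varphi^*\lambda=\int_c\varphi^*\lambda+\int_c\beta=\int_c\lambda .
$$
So $f=\varphi\circ h$ is the required homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{squeezing}]
For the first statement approximate a compactly supported diffeomorphism equal to $z\mapsto\varepsilon z/2$ on the unit ball. For the second one consider the divergence-free linear field $(-z_1,z_2,0,\dots,0)$. Its flow carries the closed unit ball into the cylinder in finite time. Cutting off a potential of this field outside a large ball, we get a compactly supported volume-preserving diffeomorphism which does the same. It remains to approximate it.
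\end{proof}

\begin{proof}[Proof of Corollary~\ref{darboux}]
The first statement is Theorem~\ref{symplectic-theorem} applied to a primitive of the difference of the two forms. In the local case we cut this primitive off outside a ball.

On the torus we can take $\Theta=\frac12\omega_0(y-x,\,dx+dy)$. Fix a small vector $v\ne0$. By Theorem~\ref{symplectic-theorem} there is a volume-preserving homeomorphism $h$ with $\dist(h,\id)<|v|$ and $\mathcal A_h(c)=-\int_c\omega_0(v,dx)$. The homeomorphism $f=h+v$ has no fixed points. The curves $c$ and $h\circ c$ are homotopic, so $\mathcal A_f(c)=\mathcal A_h(c)+\int_c\omega_0(v,dx)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{heisenberg}]
Write $\mathbb H^n=\C^n\times\R$ with the product
$$
(z,t)(z',t')=\bigl(z+z',\ t+t'-\tfrac12\omega_0(z,z')\bigr).
$$
The form $\theta_0=dt+\lambda$ is left invariant, and the Carnot--Carath\'eodory distance from the origin to $(z,t)$ is comparable to $|z|+|t|^{1/2}$. Apply Theorem~\ref{contact-theorem} with $\beta=0$ to the quotient of $\mathbb H^n$ by a cocompact lattice, and lift the result to the universal cover. We obtain a homeomorphism $F=(z,t)$ of $\R^{2n+1}$, of class $C^\alpha$ in the Euclidean sense, with $F^*\theta_0=0$.

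The integral of $\theta_0$ along the image of a segment $[x,y]$ vanishes, so
$$
F(x)^{-1}F(y)=\Bigl(z(y)-z(x),\ -\frac12\int_{[x,y]}\omega_0\bigl(z-z(x),dz\bigr)\Bigr).
$$
On bounded sets the first component is $O(|x-y|^\alpha)$, and by~\eqref{young} the second one is $O(|x-y|^{2\alpha})$. Hence the Carnot--Carath\'eodory distance between $F(x)$ and $F(y)$ is $O(|x-y|^\alpha)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{liouville}]
We use the usual commutator argument (compare~\cite{CDS}). All estimates are on a fixed bounded set. Put $S(x)=\int_{f\circ c}\lambda-\int_c\lambda$, where $c$ is any Lipschitz path from the origin to $x$. This does not depend on $c$, since $f$ is symplectic. By~\eqref{young},
$$
S(y)-S(x)=\tfrac12\omega_0\bigl(f(x),f(y)-f(x)\bigr)-\tfrac12\omega_0(x,y-x)+O(|x-y|^{2\alpha}).
$$
Let $f_r$ and $S_r$ be the mollifications at the scale $r$. Integrating this identity against the derivative of the mollifier, and using $f_r-f=O(r^\alpha)$ and $Df_r=O(r^{\alpha-1})$, we get
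$$
\beta_r:=f_r^*\lambda-\lambda-dS_r=O(r^{2\alpha-1}).
$$
Therefore $f_r^*\omega_0^n-\omega_0^n=d\beta_r\wedge\Xi_r$, where the form $\Xi_r=\sum_{k=0}^{n-1}f_r^*\omega_0^k\wedge\omega_0^{n-1-k}$ is closed and is $O(r^{(2n-2)(\alpha-1)})$.

Let $\chi\ge0$ be a smooth compactly supported function, and let $D$ be a large ball containing the preimage of the convex hull of $\supp\chi$ in its interior. For small $r$, integration by parts gives
$$
\int_D(\chi\circ f_r)\,\bigl(f_r^*\omega_0^n-\omega_0^n\bigr)=-\int_Dd(\chi\circ f_r)\wedge\beta_r\wedge\Xi_r=O\bigl(r^{(2n+1)\alpha-2n}\bigr),
$$
which tends to zero. Since $f$ is a homeomorphism, the degree of $f_r|_D$ over $\supp\chi$ is $\pm1$, and so $\int_D(\chi\circ f_r)f_r^*\omega_0^n=\pm\int\chi\,\omega_0^n$. In the limit $\int(\chi\circ f)\,\omega_0^n=\pm\int\chi\,\omega_0^n$. The sign is positive because $\chi\ge0$. Hence $f$ preserves volume.
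\end{proof}

\end{document}
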